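# Monotone games can be learned from payoffs alone at the optimal rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider monotone games with convex action sets in which each player observes only a noisy value of its own cost. We give an uncoupled algorithm that finds an $\varepsilon$-Nash equilibrium in $\mathrm{poly}(d)\cdot\tilde O(\varepsilon^{-2})$ rounds, where $d$ is the total dimension. The costs are assumed bounded. No smoothness, Lipschitz constant, strong monotonicity, potential or zero-sum structure is needed. The exponent $2$ is optimal, even for centralized algorithms. With a shared random seed, the algorithm also yields the optimal $L^p$ last-iterate rate $t^{-1/(2+p)}$ for $0<p\le2$. We show that the usual route, through the gap function of the variational inequality, cannot give these results: that gap cannot be reduced faster than $T^{-1/4}$.

## 1. Introduction

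Mertikopoulos, Belmega, Negrel and Sanguinetti [1] showed that players with noisy gradient feedback can learn equilibria of stable games over sets of semidefinite matrices. Their checkable criterion for global stability is a strict form of Rosen's monotonicity [2]. They asked whether one can allow general convex action sets, and whether one can dispense with gradients. We determine the optimal rate of such gradient-free learning for all monotone games.

### 1.1 The model

Player $i\in\{1,\dots,N\}$ has a compact convex action set $K_i\subset\mathbb R^{d_i}$, $d_i\ge1$, with nonempty interior. Let $K=\prod_iK_i$. The cost $f_i:K\to[0,1]$ is Borel and convex in $x_i$. The game is **monotone** if there is a Borel selection of subgradients $F_i(x)\in\partial_{x_i}f_i(x)$ such that $F=(F_i)_i$ satisfies
$$\langle F(x)-F(y),x-y\rangle\ge0\qquad(x,y\in\operatorname{int}K).$$
Examples include convex–concave zero-sum games, games with a convex potential, zero-sum polymatrix games, and Cournot games with linear prices. The **Nash gap** is
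$$\operatorname{Gap}(x)=\max_i\Big(f_i(x)-\inf_{y\in K_i}f_i(y,x_{-i})\Big).$$

In round $t$ the players simultaneously choose $X_i^t\in K_i$. Player $i$ then observes one number $Y_i^t\in[0,1]$. Its conditional mean, given the past and the players' current random choices, is $f_i(X^t)$.

An algorithm is **uncoupled** if each player uses only its own action set, its own observations, private randomness, the round number, and common input parameters. These parameters include an integer $d\ge\sum_id_i$.

### 1.2 Previous results

- **Smooth, strongly monotone games.** Bravo, Leslie and Mertikopoulos [3] obtained squared distance $O(T^{-1/3})$ to the equilibrium. This was improved to $\tilde O(T^{-1/2})$ in [4, 5, 6].
- **Merely monotone games.** Tatarenko and Kamgarpour [7] proved asymptotic convergence. For smooth games, Dong, Wang and Yu [8] give a last-iterate rate $T^{-1/4}$ in a game-dependent Bregman divergence. This corresponds to $T^{-1/8}$ for the gap (see [9]).
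- **Games in which regret controls the gap.** For one player, $\mathrm{poly}(d)\tilde O(\varepsilon^{-2})$ samples suffice [12]. Averaging the play of a $\sqrt T$-regret bandit algorithm [13] extends this to two-player zero-sum and socially concave games [14]. That reduction uses structure of the costs in the opponents' actions, which monotonicity does not provide.
- **Last iterates in bilinear games.** For zero-sum matrix games, Fiegel et al. [9] showed that the optimal $L^p$ rate is $t^{-1/(2+p)}$ for $0<p\le2$. Their upper bound uses a shared seed. Further $t^{-1/4}$ guarantees are known for matrix games [10] and for bilinear games on convex sets [11].

To my knowledge, the rate $T^{-1/2}$ was not known for general monotone games, even for smooth costs, fixed dimension and centralized algorithms.

### 1.3 New results

**Theorem 1.** There are an absolute constant $C$ and an uncoupled algorithm with the following property. For every monotone game and all $\varepsilon,\delta\in(0,\frac12]$, after at most
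$$C\,d^{16}\,\varepsilon^{-2}\log^{21}\frac d{\varepsilon\delta}$$
rounds each player outputs an action $\hat x_i\in K_i$, and $\operatorname{Gap}(\hat x)\le\varepsilon$ with probability at least $1-\delta$.

Each round costs each player one Euclidean projection. For polytopes and spectrahedra, including the action sets of [1], this is a semidefinite program of polynomial size. The exponents $16$ and $21$ have not been optimized.

The next theorem concerns the actions actually played. Here $\tilde O$ hides powers of $\log(2dt)$ or $\log(2dT)$, and constants depending on $p$.

**Theorem 2.**

(a) Fix $p\in(0,2]$. If the players share a random seed, an otherwise uncoupled algorithm achieves, in every monotone game and at every time $t$,
$$\big(\mathbb E\operatorname{Gap}(X^t)^p\big)^{1/p}=\tilde O\big((d^{16}/t)^{1/(2+p)}\big).$$

(b) Without shared randomness, an uncoupled algorithm achieves $\sum_{t\le T}\mathbb E\operatorname{Gap}(X^t)=\tilde O(d^{16/3}T^{2/3})$ for all $T$.

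All these exponents of $\varepsilon$, $t$ and $T$ are optimal. Part (c) below concerns the Minty gap $\operatorname{MG}(x)=\sup_y\langle F(y),x-y\rangle$, the standard measure of progress for monotone variational inequalities.

**Theorem 3.** Fix $T\ge1$ and any algorithm, possibly centralized, that plays $T$ rounds and outputs $\hat x$. Each of the following holds for some two-player monotone game on $[-1,1]^2$.

(a) $\operatorname{Gap}(\hat x)\ge T^{-1/2}/64$ with probability at least $1/4$.

(b) For a given $p\in(0,2]$, $\sum_{t\le T}\mathbb E\operatorname{Gap}(X^t)^p\ge2^{-14}\,T^{2/(2+p)}$.

(c) The costs are $1$-Lipschitz, and $\operatorname{MG}(\hat x)\ge T^{-1/4}/80$ with probability at least $1/4$. If $F$ is also required to be $1$-Lipschitz, the same holds with $T^{-1/3}/80$.

Parts (a) and (b) adapt known two-point arguments, in particular that of [9]. Part (c) shows that Theorem 1 cannot be proved by making the Minty gap small.

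### 1.4 The idea

Each player randomizes over an ellipsoid. The induced game, whose actions are ellipsoids, is again monotone, and its gradients can be estimated from costs. We follow a regularization path in this game. The regularizer has three parts:

1. A log-determinant keeps the ellipsoids nondegenerate.
2. Very weak anchors on the centers make each point of the path learnable in $\mathrm{poly}(d)\tilde O(\varepsilon^{-2})$ rounds.
3. A linear bonus rewards large ellipsoids, measured in a frame that only shrinks.

The bonus has two uses. It gives a potential function which shows that the ellipsoids never outgrow the frame. It also cancels the bias that the anchors create against distant unilateral deviations.

Several ingredients have precedents. One-point and ellipsoidal gradient estimates come from [15, 16]. Convexity in location–scale parameters with a log-determinant term is familiar from variational inference [17]. The anchors are inspired by recursive regularization [18, 19]. Theorem 2 uses the explore-or-exploit conversion of [9].

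**Notation.** We write $\|\cdot\|$ for the Euclidean or Frobenius norm, $B$ for the unit ball, and $\operatorname{sym}H=(H+H^\top)/2$. The positive part of a symmetric matrix $H$ is $H_+$. Matrices on the joint space are always block diagonal, with one block per player. The subscript $i$ denotes a player, and $j,k$ denote phases.

## 2. The game on ellipsoids

### 2.1 Normalization

Each player fixes a compact convex set $\mathcal E_i\subset\mathbb R^{d_i}\times\mathbb R^{d_i\times d_i}$ with three properties.

- **(E1)** If $(\mu,A)\in\mathcal E_i$, then $\mu+AB\subset K_i$.
- **(E2)** If $(\mu,A)\in\mathcal E_i$ and $O$ is orthogonal, then $(\mu,AO)\in\mathcal E_i$.
- **(E3)** If $\mu\pm h\in K_i$ and $\|e\|=1$, then $(\mu,he^\top)\in\mathcal E_i$.

The set of all pairs with $\mu+AB\subset K_i$ always qualifies.

Suppose $K_i=\{x:\mathcal L(x)\succeq0\}$, where $\mathcal L$ is affine with linear part $\mathcal L_0$. Then one may instead use a standard matrix inequality from robust optimization [20]. Form the block matrix with $d_i+1$ diagonal blocks $\mathcal L(\mu)$, with $\mathcal L_0(Ae_1),\dots,\mathcal L_0(Ae_{d_i})$ in the rest of the first block row and column, and with zeros elsewhere. Require it to be positive semidefinite. Testing on $(\xi,u_1\xi,\dots,u_{d_i}\xi)$ with $\|u\|=1$ gives (E1). Conjugating by $\operatorname{diag}(1,O)\otimes I$ gives (E2). For $A=he_1^\top$ the condition is equivalent to $\mathcal L(\mu\pm h)\succeq0$, which gives (E3).

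By (E3) and convexity, $\mathcal E_i$ contains a pair with $A$ invertible. An affine change of a player's own coordinates preserves monotonicity, the Nash gap and (E1)–(E3). So we may assume that $(0,I)$ maximizes $|\det A|$ on $\mathcal E_i$. First-order optimality, (E1) and (E3) then give
$$\operatorname{tr}A\le d_i\ \text{ for }(\mu,A)\in\mathcal E_i,\qquad B\subset K_i,\qquad\operatorname{diam}K_i\le2d_i.\tag{1}$$

Put $\sigma=\varepsilon/5$, $K'=(1-\sigma)K$ and $\mathcal E'=(1-\sigma)\prod_i\mathcal E_i$. For $x\in K'$ we have $x_i+\sigma B\subset K_i$. Since $0\le f_i\le1$,
$$\|F_i(x)\|\le1/\sigma\qquad(x\in K').\tag{2}$$

### 2.2 Smoothing

Let $\Lambda\ge2$ be a parameter, fixed in Section 3. Let $U=(U_i)_i$ have independent blocks, where $U_i$ has density proportional to $(1-\|u\|^2)_+^\Lambda$ on $\mathbb R^{d_i}$. This law is orthogonally invariant. The negative gradient of its log-density is
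$$s(u)=\frac{2\Lambda u}{1-\|u\|^2}.$$
For $(\mu,A)\in\mathcal E'$ and $X=\mu+AU$, define
$$g(\mu,A)=\mathbb EF(X),\qquad G(\mu,A)=\operatorname{diag}\big(\mathbb E[F_i(X)U_i^\top]\big)_i.$$
For orthogonal $O$ we have
$$g(\mu,AO)=g(\mu,A),\qquad G(\mu,AO)=G(\mu,A)\,O.\tag{3}$$

Suppose $A$ is invertible. The function $u\mapsto f_i(\mu_i+A_iu,X_{-i})$ is Lipschitz on $B$, with gradient $A_i^\top F_i$ almost everywhere. Integration by parts gives
$$A_i^\top g_i=\mathbb E[f_i(X)s(U_i)],\qquad A_i^\top G_i=\mathbb E\big[f_i(X)\big(s(U_i)U_i^\top-I\big)\big].\tag{4}$$
In particular, $A^\top G$ is symmetric. After the substitution $x=\mu+Au$, the right sides of (4) integrate $f_i$ against continuous, compactly supported kernels. Hence $g$ and $G$ are continuous where $A$ is invertible.

### 2.3 A divergence

For $S,S'\succ0$ let $D(S,S')=\langle S^{-1}-S'^{-1},S'-S\rangle$.

**Lemma 4.** Suppose $D(S,S')\le r^2$, where $r\ge0$.

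1. $\|S^{-1/2}(S'-S)S^{-1/2}\|\le r+r^2$.
2. $\log\det S'\ge\log\det S-\sqrt d\,r$.
3. If $S\succeq(1-\gamma)I$ with $0\le\gamma<1$, then $\|(I-S')_+\|\le r+\gamma\sqrt d$.
4. If $S,S'\preceq\Lambda I$, then $D(S,S')\ge\|S'-S\|^2/\Lambda^2$.

*Proof.* Let $\lambda_a$ be the eigenvalues of $W=S^{-1/2}S'S^{-1/2}$, and let $\tau_a=|\lambda_a^{1/2}-\lambda_a^{-1/2}|$. Then $D=\sum_a\tau_a^2$. Parts 1 and 2 follow from $|\lambda_a-1|\le\tau_a+\tau_a^2$ and $|\log\lambda_a|\le\tau_a$.

For part 3, $S'$ has the same spectrum as $W^{1/2}SW^{1/2}\succeq(1-\gamma)W$, and $1-(1-\gamma)\lambda_a\le\tau_a+\gamma$. Part 4 follows from $D=\|S^{-1/2}(S'-S)S'^{-1/2}\|^2$. ∎

## 3. The algorithm

### 3.1 Parameters

Let $C_0,C_1$ be large absolute constants, chosen in that order. Set
$$\ell=\log\frac d{\varepsilon\delta},\qquad\Lambda=C_0d\ell,\qquad\eta=\frac1\Lambda,\qquad\rho=\frac1{\Lambda^2},\qquad c=\frac18,$$
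$$\kappa=\Big\lceil\log_2\frac{2d}{\sigma^2}\Big\rceil,\qquad L_*=\frac\sigma{\kappa\Lambda}.$$
Let $J$ be the least integer with $(1+\eta)^JL_*\ge\Lambda^6/\sigma$. Put
$$L_k=(1+\eta)^{J-k}L_*,\qquad\beta=\frac{L_*}{16(J+2)},\qquad M=\frac{13\sqrt d\,\Lambda}\beta,\qquad n=\Big\lceil\frac{C_1M^2\ell}{\rho^4}\Big\rceil.$$
Both $\eta J$ and $\log(1/\beta)$ are $O(\ell+\log C_0)$, with absolute implied constants. So we can fix $C_0$ such that
$$\eta d\,(3+50\eta J)\le10^{-3},\qquad24\sqrt d\,\Lambda\,2^d(2/3)^\Lambda/\beta\le\rho^2/8.\tag{5}$$
In particular $\Lambda\ge3000d$.

There are $J+1$ phases of $n$ rounds each. We have $J=O(d\ell^2)$, $1/\beta=O(d^2\ell^4/\varepsilon)$ and $n=O(d^{15}\ell^{19}/\varepsilon^2)$. This gives the number of rounds in Theorem 1.

### 3.2 A phase

Phase $k\in\{0,\dots,J\}$ has an anchor $a_k$, a linear tilt $w_k$ and an invertible frame $P_k$. Initially $a_0=w_0=0$ and $P_0=(1-\sigma)I$. Ellipsoids are described by coordinates $z=(m,S)$, with $S$ symmetric, through
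$$\mu=a_k+\frac{L_k}\beta P_km,\qquad A=P_kS,\qquad X^z=\mu+AU.\tag{6}$$
The feasible set and the working set are
$$\mathcal Z_k=\{z:S\succeq0,\ (\mu,A)\in\mathcal E'\},$$
$$\mathcal W_k=\{z\in\mathcal Z_k:\ \|m_i\|\le1,\ S_i\succeq\tfrac12I,\ \operatorname{tr}S_i\le\Lambda\text{ for all }i\}.$$
Both are products, over the players, of compact convex sets.

Start from any $z^1\in\mathcal W_k$. In round $t=1,\dots,n$ of the phase, write $z^t=(m,S)$ and do the following.

1. Draw a fresh $U$, play $X^{z^t}$, and observe $(Y_i)_i$. Let $\tilde Y_i=Y_i\mathbf 1\{\|U_i\|^2\le\frac12\}$.
2. Form $\hat\Phi^t$, whose $i$th block is
$$\left(\frac{\tilde Y_iS_i^{-1}s(U_i)+(P_k^\top w_k)_i}\beta+m_i,\quad\frac{\tilde Y_i}{L_k}\operatorname{sym}\Big(S_i^{-1}\big(s(U_i)U_i^\top-I\big)\Big)-S_i^{-1}-cI\right).$$
3. Let $z^{t+1}$ be the Euclidean projection of $z^t-\hat\Phi^t/(\rho t)$ onto $\mathcal W_k$.

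Let $\bar z_k=(\bar m_k,\bar S_k)$ be the average of $z^1,\dots,z^n$. Set $Q_k=I-(I-\bar S_k)_+$, and update
$$a_{k+1}=a_k+\frac{L_k}\beta P_k\bar m_k,\qquad w_{k+1}=w_k+\beta P_k^{-\top}\bar m_k,\qquad P_{k+1}=P_kQ_k.\tag{7}$$
The output is $\hat x=a_{J+1}$.

Every step acts blockwise, so the algorithm is uncoupled. A player whose factor of $\mathcal W_k$ is empty plays and outputs $0$ from then on. This does not happen on the event analyzed below.

We have $\frac12I\preceq Q_k\preceq I$ and $P_k^\top w_k=\beta\sum_{j<k}Q_{k-1}\cdots Q_j\bar m_j$. Therefore
$$\|(P_k^\top w_k)_i\|\le\beta J\qquad(k\le J).\tag{8}$$

## 4. Analysis of one phase

Let $\Psi(S)=-\log\det S-c\operatorname{tr}S$. This is convex, with $\nabla\Psi(S)=-S^{-1}-cI$. For $z\in\mathcal Z_k$ with $S\succ0$, define
$$\Phi_k(z)=\Big(\beta^{-1}P_k^\top(g+w_k)+m,\quad L_k^{-1}\operatorname{sym}(P_k^\top G)+\nabla\Psi(S)\Big),$$
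where $g$ and $G$ are evaluated at the ellipsoid (6). For every $z'\in\mathcal Z_k$, using the same $U$ in $X^z$ and $X^{z'}$,
$$\begin{aligned}\langle\Phi_k(z),z-z'\rangle={}&L_k^{-1}\,\mathbb E\langle F(X^z),X^z-X^{z'}\rangle\\&+\langle\beta^{-1}P_k^\top w_k+m,\,m-m'\rangle-\langle S^{-1}+cI,\,S-S'\rangle.\end{aligned}\tag{9}$$
If also $S'\succ0$, monotonicity of $F$ gives
$$\langle\Phi_k(z)-\Phi_k(z'),z-z'\rangle\ge\|m-m'\|^2+D(S,S').\tag{10}$$

**Lemma 5.** There is a unique $z_k=(m_k,S_k)\in\mathcal Z_k$ with $S_k\succ0$ such that
$$\langle\Phi_k(z_k),z-z_k\rangle\ge0\qquad\text{for all }z\in\mathcal Z_k.\tag{11}$$

*Proof.* By (E2) and polar decomposition, $\mathcal Z_k$ contains a point $z^\circ$ with $S^\circ\succ0$. For small $\tau>0$, the set $\mathcal Z_k\cap\{S\succeq\tau I\}$ is compact and convex and contains $z^\circ$. The operator $\Phi_k$ is continuous there. By Brouwer's theorem, the variational inequality on this set has a solution $z^\tau$.

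By (10), $D(S^\tau,S^\circ)\le\langle\Phi_k(z^\circ),z^\circ-z^\tau\rangle$, which is bounded independently of $\tau$. So the eigenvalues of $S^\tau$ stay away from zero. For small $\tau$ the added constraint is inactive, and (11) follows. Uniqueness follows from (10). ∎

Call $z_k$ **central** if $\|m_k\|\le\frac12$, $S_k\succeq\frac34I$ and $\operatorname{tr}S_k\le\Lambda/2$. In that case every point of $\mathcal Z_k$ within distance $\rho$ of $z_k$ lies in $\mathcal W_k$.

**Lemma 6.** Condition on the history before phase $k$, and suppose $z_k$ is central. With probability at least $1-\delta/(J+1)$, we have $\|\bar z_k-z_k\|\le\rho$ and
$$\mathcal R(z):=\frac1n\sum_{t=1}^n\langle\Phi_k(z^t),z^t-z\rangle\le\rho\,(1+\|z-\bar z_k\|)\qquad\text{for all }z\in\mathcal Z_k.\tag{12}$$

*Proof.* **The estimator.** If $\|u\|^2\le\frac12$, then $\|s(u)\|$ and $\|s(u)u^\top-I\|$ are at most $3\Lambda$. On $\mathcal W_k$ we have $S^{-1}\preceq2I$. With (8) and $\beta\le L_k$, this shows that each block of $\hat\Phi^t$ has norm at most $13\Lambda/\beta$. Hence $\|\hat\Phi^t\|\le M$.

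By (4), the estimator would be unbiased without the truncation of $Y_i$. The normalizing constant of the density of $U_i$ is at least $(3/4)^\Lambda2^{-d}\operatorname{vol}(B)$. Therefore
$$\mathbb E\big[\|s(U_i)\|\,\mathbf 1\{\|U_i\|^2>\tfrac12\}\big]\le4\Lambda\,2^d(2/3)^\Lambda.$$
On the event $\|U_i\|^2>\frac12$, the discarded part of block $i$ has norm at most $6\|s(U_i)\|/\beta$. By (5) we can thus write
$$\hat\Phi^t=\Phi_k(z^t)+e^t+\xi^t,$$
where $\|e^t\|\le\rho^2/8$ and the $\xi^t$ are martingale differences with $\|\xi^t\|\le2M$.

**Concentration.** Let $V=\frac1n\sum_t\|z^t-z_k\|^2$ and $\delta'=\delta/(2(J+1))$. By Hoeffding's lemma, for each $\lambda>0$ the process
$$\exp\sum_t\big(-\lambda\langle\xi^t,z^t-z_k\rangle-2\lambda^2M^2\|z^t-z_k\|^2\big)$$
is a supermartingale. Take $\lambda=\rho/(8M^2)$. With probability at least $1-\delta'$,
$$-\frac1n\sum_t\langle\xi^t,z^t-z_k\rangle\le\frac{\rho V}4+\frac{8M^2\log(1/\delta')}{\rho n}.$$
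We also use the Hilbert-space Azuma inequality [21]: for martingale differences of norm at most $b$, $\Pr(\|\sum_{t\le n}\xi^t\|\ge x)\le2e^{-x^2/(2nb^2)}$. For large $C_1$ it gives $\|\frac1n\sum_t\xi^t\|\le\rho^2/8$ with probability at least $1-\delta'$. Assume both events hold.

**Descent.** For $z\in\mathcal W_k$, nonexpansiveness of the projection gives
$$\langle\hat\Phi^t,z^t-z\rangle\le\frac{\rho t}2\big(\|z^t-z\|^2-\|z^{t+1}-z\|^2\big)+\frac{M^2}{2\rho t}.$$
For large $C_1$ we have $M^2\big(1+\log n+8\log(1/\delta')\big)/(\rho n)\le\rho^3/8$. Summing over $t$, we obtain for all $z\in\mathcal W_k$
$$\mathcal R(z)\le\frac\rho{2n}\sum_t\|z^t-z\|^2+\frac{\rho V}4+\frac{\rho^3}8+\frac{\rho^2}8\big(\sqrt V+2\|z-z_k\|\big).\tag{13}$$

By (10), (11) and Lemma 4(4), $\mathcal R(z_k)\ge\rho V$. Then (13) at $z=z_k$ gives $2V\le\rho^2+\rho\sqrt V$. Hence $\sqrt V\le\rho$, and so $\|\bar z_k-z_k\|\le\rho$.

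Now (13) gives $\mathcal R(z)\le3\rho^3$ for all $z\in\mathcal Z_k$ within distance $\rho$ of $z_k$. The function $\mathcal R$ is affine, and $\mathcal R(z_k)\ge0$. Therefore $\mathcal R(z)\le3\rho^2\max\{\rho,\|z-z_k\|\}$ on all of $\mathcal Z_k$. This implies (12). ∎

## 5. The solutions stay central

Let $(\mu_k,A_k)$ be the ellipsoid of $z_k$, and let $g_k,G_k$ be the values of $g,G$ there. Changing the frame changes which matrices $A$ are represented by a symmetric $S$. We first show that (11) extends to all of $\mathcal E'$.

**Lemma 7.** Let $\Gamma_k=P_k^\top G_k-L_k(S_k^{-1}+cI)$. For every $(\mu,A)\in\mathcal E'$,
$$\langle g_k+w_k+\beta P_k^{-\top}m_k,\ \mu-\mu_k\rangle+\langle\Gamma_k,\ P_k^{-1}A-S_k\rangle\ge0.\tag{14}$$

*Proof.* If $P_k^{-1}A$ is symmetric positive semidefinite, this is (11) multiplied by $L_k$.

In general, let $\Delta=P_k^{-1}A-S_k$, $Z_t=S_k+t\Delta$ and $S(t)=(Z_tZ_t^\top)^{1/2}$. By convexity, polar decomposition and (E2), the pair $(\mu_k+t(\mu-\mu_k),P_kS(t))$ lies in $\mathcal E'$ for $t\in[0,1]$. Apply the symmetric case, divide by $t$ and let $t\downarrow0$. This gives (14) with $\dot S=S'(0)$ in place of $\Delta$, where
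$$S_k\dot S+\dot SS_k=\Delta S_k+S_k\Delta^\top.$$
By (4), $S_kP_k^\top G_k$ is symmetric. Hence $\Gamma_k=HS_k$ for a symmetric matrix $H$, and
$$\langle\Gamma_k,\dot S\rangle=\tfrac12\langle H,S_k\dot S+\dot SS_k\rangle=\tfrac12\langle H,\Delta S_k+S_k\Delta^\top\rangle=\langle\Gamma_k,\Delta\rangle.\qquad∎$$

**Proposition 8.** The point $z_0$ is central. If $k<J$ and $\|\bar z_j-z_j\|\le\rho$ for all $j\le k$, then $z_{k+1}$ is central.

*Proof.* **Step 0: the first phase.** The point $z^\circ=(0,I)$ lies in $\mathcal Z_0$, and $\operatorname{tr}S_0\le\operatorname{tr}I\le d$ by (1). By (9)–(11), (1) and (2),
$$\|m_0\|^2+D(I,S_0)\le\langle\Phi_0(z^\circ),z^\circ-z_0\rangle\le\frac{2d^2}{\sigma L_0}+(1+c)\operatorname{tr}(S_0-I)\le\rho^2.$$
Lemma 4(3) gives $\|(I-S_0)_+\|\le\rho$. So $z_0$ is central. Also $-\Psi(S_0)\le2\operatorname{tr}S_0\le2d$.

**Step 1: the old solution in the new frame.** Fix $j\le k$, and write
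$$Q=Q_j,\qquad b_j=\|I-Q\|,\qquad R=Q^{-1}\bar S_j,\qquad E=Q^{-1}(S_j-\bar S_j).$$
The matrices $Q$ and $R$ are obtained from $\bar S_j$ by replacing each eigenvalue $\lambda$ with $\min(\lambda,1)$ and $\max(\lambda,1)$, respectively. Therefore
$$I\preceq R\preceq\Lambda I,\qquad R=\bar S_j+I-Q,\qquad(Q-I)R=Q-I,\qquad\|E\|\le2\rho.$$
Choose an orthogonal $O$ such that
$$S^+=Q^{-1}S_jO=(R+E)O$$
is symmetric positive definite. Its eigenvalues are the singular values of $R+E$, so they lie in $[1-2\rho,\Lambda+1]$.

We have $S^+=RO+EO$ and, by transposing, $OS^+=R+E^\top$. Subtracting gives
$$(O-I)S^++R(O-I)=E^\top-EO.$$
Take the inner product with $O-I$, and use $S^+\succ0$ and $R\succeq I$. This yields
$$\|O-I\|\le2\|E\|\le4\rho.\tag{15}$$

Put $m^+=(1+\eta)Q^{-1}(m_j-\bar m_j)$, so that $\|m^+\|\le3\rho$. In the coordinates of phase $j+1$, the point $z^+=(m^+,S^+)$ represents $(\mu_j,A_jO)$. In particular $z^+\in\mathcal Z_{j+1}$. Define
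$$\Delta z=(\Delta m,\Delta S)=z_{j+1}-z^+,\qquad r_j=\big(\|\Delta m\|^2+D(S^+,S_{j+1})\big)^{1/2},\qquad r_{-1}=0.$$
Lemma 4(3) gives $\|(I-S_{j+1})_+\|\le r_j+2\rho\sqrt d$. The map $H\mapsto H_+$ is nonexpansive. Together with Step 0, this shows that
$$b_j=\|(I-\bar S_j)_+\|\le r_{j-1}+\eta\qquad(0\le j\le k).\tag{16}$$

**Step 2: comparing consecutive solutions.** Apply Lemma 7 in phase $j$ to the pair $(\mu_{j+1},A_{j+1}O^\top)$. The following identities hold:
$$\mu_{j+1}-\mu_j=\frac{L_{j+1}}\beta P_{j+1}\Delta m,\qquad P_j^{-1}A_{j+1}O^\top-S_j=Q\,\Delta S\,O^\top,$$
$$w_j+\beta P_j^{-\top}m_j=w_{j+1}+\beta P_j^{-\top}(m_j-\bar m_j),$$
$$Q\Gamma_jO=P_{j+1}^\top G_jO-L_j\big((S^+)^{-1}+cQO\big).$$
After division by $L_{j+1}$, inequality (14) therefore reads
$$\begin{aligned}&\big\langle\beta^{-1}P_{j+1}^\top(g_j+w_{j+1})+Q(m_j-\bar m_j),\ \Delta m\big\rangle\\&\quad+\big\langle L_{j+1}^{-1}P_{j+1}^\top G_jO-(1+\eta)\big((S^+)^{-1}+cQO\big),\ \Delta S\big\rangle\ge0.\end{aligned}$$
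By (10) and (11), $r_j^2\le-\langle\Phi_{j+1}(z^+),\Delta z\rangle$. By (3), the values of $g$ and $G$ at $z^+$ are $g_j$ and $G_jO$. When we add the two inequalities, all terms involving the game cancel:
$$r_j^2\le\eta\langle\nabla\Psi(S^+),\Delta S\rangle-\langle m^+-Q(m_j-\bar m_j),\Delta m\rangle-(1+\eta)c\,\langle QO-I,\Delta S\rangle.\tag{17}$$

By convexity, the first term is at most $\eta[\Psi(S_{j+1})-\Psi(S^+)]$. The second is at most $4\rho r_j$.

For the third, write $QO-I=(Q-I)+Q(O-I)$. For symmetric $H$ and $S\succ0$ we have $\|S^{1/2}HS^{1/2}\|\le\|HS\|$. With (15), this gives
$$\|(S^+)^{1/2}(QO-I)(S^+)^{1/2}\|\le\|(Q-I)(R+E)\|+4\rho(\Lambda+1)\le b_j+5\eta.$$
By Lemma 4(1), the third term of (17) is at most $\frac17(b_j+5\eta)(r_j+r_j^2)$.

We prove by induction on $k$ that $r_k\le\frac1{10}$, so we may assume $r_{j-1}\le\frac1{10}$. Then $b_j+5\eta\le1$ by (16), and
$$r_j^2\le\eta[\Psi(S_{j+1})-\Psi(S^+)]+\eta r_j+\tfrac17b_jr_j+\tfrac17r_j^2.$$
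Using $\eta r_j\le r_j^2/4+\eta^2$ and $b_jr_j\le(b_j^2+r_j^2)/2$, we get
$$\tfrac12r_j^2\le\eta[\Psi(S_{j+1})-\Psi(S^+)]+\tfrac1{14}b_j^2+\eta^2.\tag{18}$$

**Step 3: the cost of changing the frame.** Since $\frac12I\preceq Q\preceq I$, we have $-\log\det Q\le2\operatorname{tr}(I-Q)\le2\sqrt d\,b_j$. The trace of $S^+$ is the nuclear norm of $R+E$, so
$$\operatorname{tr}S^+\le\operatorname{tr}R+2\rho\sqrt d\le\operatorname{tr}S_j+\sqrt d\,b_j+3\rho\sqrt d.$$
Consequently
$$\Psi(S_j)-\Psi(S^+)=-\log\det Q+c(\operatorname{tr}S^+-\operatorname{tr}S_j)\le3\sqrt d\,b_j+\eta.$$
Insert this in (18). Use $3\eta\sqrt d\,b_j\le b_j^2/20+45\eta^2d$, and then $b_j^2\le2r_{j-1}^2+2\eta^2$. The result is
$$\tfrac12r_j^2\le\eta[\Psi(S_{j+1})-\Psi(S_j)]+\tfrac14r_{j-1}^2+48\eta^2d.\tag{19}$$

**Step 4: summation.** Sum (19) over $j=0,\dots,k$ and use $-\Psi(S_0)\le2d$:
$$\tfrac14r_k^2+\eta\log\det S_{k+1}+\eta c\operatorname{tr}S_{k+1}\le2\eta d+48\eta^2dJ.$$
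By Lemma 4(2), $\log\det S_{k+1}\ge-d-\sqrt d\,r_k$. Also $\eta\sqrt d\,r_k\le r_k^2/8+2\eta^2d$. Hence, by (5),
$$\tfrac18r_k^2+\tfrac18\eta\operatorname{tr}S_{k+1}\le\eta d(3+50\eta J)\le10^{-3}.$$
Thus $r_k\le\frac1{10}$, which closes the induction, and $\operatorname{tr}S_{k+1}\le\Lambda/2$. Finally, $\|m_{k+1}\|\le r_k+3\rho\le\frac12$ and $\|(I-S_{k+1})_+\|\le r_k+2\rho\sqrt d\le\frac14$. So $z_{k+1}$ is central. ∎

## 6. Proof of Theorem 1

By Lemma 6, Proposition 8 and a union bound, with probability at least $1-\delta$ every $z_k$ is central and the conclusions of Lemma 6 hold in every phase. Fix such an outcome. From now on, expectations are over a fresh copy of $U$ only.

We work in phase $J$ and drop its index, so $L=L_*$. The center $\bar\mu$ of $\bar z$ is the output. Put $\bar X=X^{\bar z}=\frac1n\sum_tX^{z^t}$, and fix a player $i$.

**An inequality for unilateral changes of the center.** Let $z=(m,S)\in\mathcal Z$ have a center $\mu$ that differs from $\bar\mu$ only in block $i$. Monotonicity, (9) and Jensen's inequality give
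$$\begin{aligned}L^{-1}\mathbb E\langle F(X^z),\bar X-X^z\rangle&\le\frac1{nL}\sum_t\mathbb E\langle F(X^{z^t}),X^{z^t}-X^z\rangle\\&\le\mathcal R(z)+\langle\beta^{-1}P^\top w+\bar m,\,m-\bar m\rangle+d+c\operatorname{tr}\bar S-c\operatorname{tr}S.\end{aligned}$$
By (8), the inner product is at most $(J+1)\|m-\bar m\|$. By (12),
$$\mathcal R(z)\le\rho\big(1+\|m-\bar m\|+\operatorname{tr}S+\operatorname{tr}\bar S\big).$$
Centrality gives $\operatorname{tr}\bar S\le\Lambda$. By the choice of $\beta$, $(J+2)\|m-\bar m\|=\frac1{16}\|P^{-1}(\mu-\bar\mu)\|$. We conclude that
$$\mathbb E\langle F(X^z),\bar X-X^z\rangle\le L\Lambda+\frac L{16}\Big(\|P^{-1}(\mu-\bar\mu)\|-\operatorname{tr}S\Big).\tag{20}$$

**Deviating to a segment.** Let $y\in(1-\sigma)K_i$ with $y\ne\bar\mu_i$. Put
$$h=\frac{y-\bar\mu_i}2,\qquad v=P_i^{-1}h,\qquad e=\frac v{\|v\|},\qquad S^y=\|v\|\,ee^\top.$$
Then $P_iS^y=he^\top$. By (E3), the ellipsoid with center $\bar\mu_i+h$ and shape $S^y$ is feasible. Its random point $W=\bar\mu_i+h+h\langle e,U_i\rangle$ lies on the segment $[\bar\mu_i,y]$, and its mean is the midpoint.

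For $\theta\in[0,1]$, define $z(\theta)\in\mathcal Z$ as follows. Player $i$ has center $\bar\mu_i+\theta h$ and shape $(1-\theta)\bar S_i+\theta S^y$. The other players have centers $\bar\mu_{-i}$ and shape zero. The corresponding random action is
$$X(\theta)=\big(\bar X_i+\theta(W-\bar X_i),\ \bar\mu_{-i}\big).$$
For this point, $\operatorname{tr}S\ge\theta\|v\|=\|P^{-1}(\mu-\bar\mu)\|$. So the right side of (20) is at most $L\Lambda$.

The vector $X(\theta)$ depends only on $U_i$, while $\bar X_{-i}-\bar\mu_{-i}$ has mean zero and is independent of $U_i$. So only block $i$ contributes to the left side of (20), and
$$\theta\,\mathbb E\langle F_i(X(\theta)),W-\bar X_i\rangle\ge-L\Lambda.$$
Let $\psi(\theta)=\mathbb Ef_i(X(\theta))$. The subgradient inequality now gives $\psi(\theta)\le\psi(2\theta)+L\Lambda$ for $\theta\le\frac12$. Iterating,
$$\psi(2^{-\kappa})\le\psi(1)+\kappa L\Lambda=\psi(1)+\sigma.$$
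By (1) and (2), $\psi(0)-\psi(2^{-\kappa})\le2^{-\kappa}\cdot2d/\sigma\le\sigma$. Using convexity in $x_i$ at both ends,
$$f_i(\bar\mu)\le\psi(0)\le\psi(1)+2\sigma\le\tfrac12f_i(\bar\mu)+\tfrac12f_i(y,\bar\mu_{-i})+2\sigma.$$
Hence $f_i(\bar\mu)\le f_i(y,\bar\mu_{-i})+4\sigma$ for every $y\in(1-\sigma)K_i$.

For arbitrary $y\in K_i$, convexity and $0\le f_i\le1$ give $f_i((1-\sigma)y,\bar\mu_{-i})\le f_i(y,\bar\mu_{-i})+\sigma$. Therefore $\operatorname{Gap}(\bar\mu)\le5\sigma=\varepsilon$. ∎

## 7. Proof of Theorem 2

Epoch $j=1,2,\dots$ runs the algorithm of Theorem 1 with $\varepsilon=2^{-j}$ and $\delta=4^{-j}$. Pad this run to exactly $N_j=\nu_j4^j$ steps, where $\nu_j=\lceil C'd^{16}(j+\log d)^{21}\rceil$ and $C'$ is an absolute constant.

The epoch consists of $N_j$ blocks of $\lceil2^{jp}\rceil$ rounds. In one round of each block, all players perform the next step of the run. In the other rounds they play the output of epoch $j-1$, or any fixed action if $j=1$.

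**(a)** Use the shared seed to place the active round uniformly at random in each block. Since $\operatorname{Gap}\le1$, every round $t$ of epoch $j$ satisfies
$$\mathbb E\operatorname{Gap}(X^t)^p\le2^{-jp}+2^{-(j-1)p}+4^{-(j-1)}\le9\cdot2^{-jp}.$$
Moreover $t\le3\nu_j2^{j(2+p)}$ and $j\le1+\log_2t$. So $2^{-j}\le(3\nu_j/t)^{1/(2+p)}$, which proves (a).

**(b)** Take $p=1$ and make the first round of each block active. Epoch $j$ contributes at most $5N_j$ to the expected total gap. If round $T$ lies in epoch $j\ge2$, the total is $O(N_j)=O(N_{j-1})$. Since $T\ge\nu_{j-1}8^{j-1}$, we have $N_{j-1}\le\nu_{j-1}^{1/3}T^{2/3}$. If round $T$ lies in epoch 1, the total is at most $T\le(8\nu_1)^{1/3}T^{2/3}$. ∎

## 8. Proof of Theorem 3

Each construction is a pair of games indexed by $\theta=\pm1$, with costs in $[\frac14,\frac34]$ and independent Bernoulli observations. Let $\mathbb P_\theta$ be the law of the transcript, including the output.

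For means $a,b\in[\frac14,\frac34]$, the Bernoulli relative entropy is at most $\frac{16}3(a-b)^2$. By the chain rule, $\mathrm{KL}(\mathbb P_+\|\mathbb P_-)$ is at most the $\mathbb P_+$-expected sum of these terms. If $\mathrm{KL}\le\frac14$, Pinsker's inequality shows that every real statistic $\zeta$ satisfies
$$\tfrac12\sum_{\theta=\pm1}\mathbb P_\theta(\theta\zeta\le0)\ge\tfrac14.\tag{21}$$

**Parts (a) and (b).** For $0<\Delta\le\frac12$, let
$$f_1(x)=\tfrac12+\tfrac18(x_1-\theta\Delta)x_2,\qquad f_2=1-f_1.$$
This game is monotone. The two players' gains from best responding sum to $(|x_1-\theta\Delta|+|x_2|+\theta\Delta x_2)/8$. Hence
$$\operatorname{Gap}(x)\ge\frac{|x_1-\theta\Delta|+|x_2|}{32},\qquad\mathrm{KL}(\mathbb P_+\|\mathbb P_-)\le\Delta^2\sum_{t\le T}\mathbb E_+|X_2^t|^2.$$

For (a), take $\Delta=\frac12T^{-1/2}$ and apply (21) to $\hat x_1$.

For (b), take $\Delta=\frac12T^{-1/(2+p)}$. If $\sum_t\mathbb E_+|X_2^t|^p\ge T^{2/(2+p)}$, the claim holds for $\theta=1$. Otherwise $\mathrm{KL}\le\frac14$. Applying (21) to each $X_1^t$ then shows that, for some $\theta$,
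$$\sum_t\mathbb E_\theta\operatorname{Gap}(X^t)^p\ge\tfrac14T(\Delta/32)^p\ge2^{-14}T^{2/(2+p)}.$$

**Part (c).** The construction hides the location of the equilibrium in a thin strip. Write $u=x_1-x_2$ and $v=x_1+x_2$, and fix $0<\gamma\le r\le1$. Let
$$\varphi(t)=(1-|t|)_+,\qquad\Theta(t)=\int_0^t\varphi,\qquad H(u)=\frac\gamma{r^2}\int_0^u\max\{-r,\min\{t,r\}\}\,dt.$$
Define
$$f_1=\tfrac12+\tfrac1{20}\Big(H(u)+\tfrac\gamma2v^2-\theta\gamma r\,\Theta(u/r)\Big),\qquad f_2=\tfrac12+\tfrac1{20}\Big(H(u)+\tfrac\gamma2v^2+\theta\gamma r\,\Theta(u/r)\Big).$$
These costs take values in $[\frac14,\frac34]$ and are $1$-Lipschitz. For a direction $\dot x$ with coordinates $(\dot u,\dot v)$,
$$20\langle F(x),\dot x\rangle=H'(u)\,\dot u+\gamma\big(v-\theta\varphi(u/r)\big)\dot v.$$
The map $F$ is continuous and piecewise affine. The quadratic form of the Jacobian of $20F$ equals $\gamma(\dot u^2/r^2\pm\dot u\dot v/r+\dot v^2)$ for $0<|u|<r$, and $\gamma\dot v^2$ for $|u|>r$. Both forms are nonnegative. So $F$ is monotone, and in particular each cost is convex in its own variable. If $r=\sqrt\gamma$, the entries of the Jacobian of $F$ are at most $3/20$ in absolute value, so $F$ is $1$-Lipschitz.

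Testing at $y=(\theta/4,\theta/4)$ gives
$$20\operatorname{MG}(x)\ge\frac\gamma4-\frac\gamma2\,\theta(x_1+x_2).$$
The costs for $\theta=1$ and $\theta=-1$ differ by at most $\gamma r/20$. Hence $\mathrm{KL}\le\frac14$ when $\gamma r=T^{-1/2}$. Apply (21) to $\hat x_1+\hat x_2$. For some $\theta$, we get $\operatorname{MG}(\hat x)\ge\gamma/80$ with probability at least $\frac14$.

The choice $\gamma=r=T^{-1/4}$ gives the first claim. The choice $\gamma=T^{-1/3}$, $r=T^{-1/6}$ gives the second. ∎

## 9. What remains open

The optimal dependence on $d$ is not determined here. The guarantees assume that all players follow the algorithm, and no regret bound against arbitrary opponents is claimed. Theorem 2(a) bounds moments and uses a shared seed, so it does not subsume the pathwise guarantee of [11] for bilinear games. Finally, the proof needs monotonicity. The optimal rate under the weaker variational stability condition of [1] is left open.

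## References

1. P. Mertikopoulos, E. V. Belmega, R. Negrel, L. Sanguinetti. Distributed stochastic optimization via matrix exponential learning. arXiv:1606.01190.
2. J. B. Rosen. Existence and uniqueness of equilibrium points for concave N-person games. *Econometrica* 33, 1965.
3. M. Bravo, D. S. Leslie, P. Mertikopoulos. Bandit learning in concave N-person games. NeurIPS 2018.
4. D. Drusvyatskiy, M. Fazel, L. J. Ratliff. Improved rates for derivative free gradient play in strongly monotone games. arXiv:2111.09456.
5. W. Ba, T. Lin, J. Zhang, Z. Zhou. Doubly optimal no-regret online learning in strongly monotone games with bandit feedback. arXiv:2112.02856.
6. T. Tatarenko, M. Kamgarpour. On the rate of convergence of payoff-based algorithms to Nash equilibrium in strongly monotone games. arXiv:2202.11147.
7. T. Tatarenko, M. Kamgarpour. Payoff-based learning of Nash equilibria in merely monotone games. *IEEE Trans. Control of Network Systems*, 2024.
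8. J. Dong, B. Wang, Y. Yu. Uncoupled and convergent learning in monotone games under bandit feedback. arXiv:2408.08395.
9. C. Fiegel, P. Ménard, T. Kozuno, M. Valko, V. Perchet. The harder path: last iterate convergence for uncoupled learning in zero-sum games with bandit feedback. ICML 2025; arXiv:2604.16087.
10. C. Fiegel, P. Ménard, T. Kozuno, M. Valko, V. Perchet. Optimal last-iterate convergence in matrix games with bandit feedback using the log-barrier. arXiv:2604.15242.
11. A. Maiti, C. J. Zhang, K. Jamieson, J. H. Morgenstern, I. Panageas, L. J. Ratliff. Efficient uncoupled learning dynamics with $\tilde O(T^{-1/4})$ last-iterate convergence in bilinear saddle-point problems over convex sets under bandit feedback. arXiv:2602.21436.
12. A. Agarwal, D. P. Foster, D. Hsu, S. M. Kakade, A. Rakhlin. Stochastic convex optimization with bandit feedback. arXiv:1107.1744.
13. S. Bubeck, Y. T. Lee, R. Eldan. Kernel-based methods for bandit convex optimization. STOC 2017.
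14. E. Even-Dar, Y. Mansour, U. Nadav. On the convergence of regret minimization dynamics in concave games. STOC 2009.
15. A. Flaxman, A. T. Kalai, H. B. McMahan. Online convex optimization in the bandit setting: gradient descent without a gradient. SODA 2005.
16. J. Abernethy, E. Hazan, A. Rakhlin. Competing in the dark: an efficient algorithm for bandit linear optimization. COLT 2008.
17. E. Challis, D. Barber. Gaussian Kullback–Leibler approximate inference. *JMLR* 14, 2013.
18. Z. Allen-Zhu. How to make the gradients small stochastically: even faster convex and nonconvex SGD. NeurIPS 2018.
19. L. Chen, L. Luo. Near-optimal algorithms for making the gradient small in stochastic minimax optimization. *JMLR* 25, 2024.
20. A. Ben-Tal, L. El Ghaoui, A. Nemirovski. *Robust Optimization*. Princeton University Press, 2009.
21. I. Pinelis. Optimum bounds for the distributions of martingales in Banach spaces. *Annals of Probability* 22, 1994.
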